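\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\newcommand{\ssec}{\subsection}
\newcommand{\sssec}{\subsubsection}
\newcommand{\on}{\operatorname}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem*{uncor}{Corollary}
\newtheorem*{unconj}{Conjecture}
\theoremstyle{remark}
\newtheorem{rmk}[subsubsection]{Remark}
\numberwithin{equation}{section}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\bP}{\mathbb P}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
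\newcommand{\Ql}{\mathbb Q_\ell}
\newcommand{\eps}{\varepsilon}
\newcommand{\dimtot}{\on{dimtot}}
\newcommand{\Fr}{\on{Fr}}
\newcommand{\Tr}{\on{Tr}}
\newcommand{\Ind}{\on{Ind}}
\newcommand{\AS}{\on{AS}}
\newcommand{\Wt}{W_{\mathrm{tors}}}
\newcommand{\rw}{\mathbf w}
\newcommand{\sM}{\mathsf M}
\newcommand{\leg}[1]{\bigl(\tfrac{#1}{k}\bigr)}
\newcommand{\step}[1]{\par\smallskip\noindent\emph{Step #1.}}

\title{A refinement of the Bloch conductor formula to local constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a regular flat projective scheme over the integers of a $p$-adic field, with $p$ odd. We attach to $X$ a Witt class that refines the parity of its Bloch intersection number. We prove that the local $\eps$-factor of the vanishing cohomology of $X$ is, up to an explicit factor, the Gauss sum of this class, if $X$ has even relative dimension or is the zero locus of a regular section of a vector bundle on a smooth projective scheme. Nothing is assumed about the special fiber. As an application, we compute the local root number of the Jacobian of any curve from any regular model.
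\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper computes \emph{local constants} of the cohomology of regular arithmetic schemes in terms of differential forms.

\ssec{Overview}

\sssec{}
The Bloch conductor formula \cite{Blo87} expresses the total dimension of the vanishing cohomology of a regular scheme over a trait as a localized Chern number. Kato and Saito \cite{KS04} proved it when the reduced special fiber has normal crossings. Beraldo and Pippi proved it for hypersurfaces in smooth schemes, which settled the Deligne--Milnor conjecture \cite{BP24}, and then in general \cite{BP25}.

\sssec{}
Over a $p$-adic field the total dimension is the exponent of a finer invariant, the local constant of Langlands and Deligne. The conductor formula gives the absolute value of this constant. We determine the constant itself. The singular locus may have any dimension, and the special fiber may have components of multiplicity divisible by $p$.

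\ssec{Some basic notation}

\sssec{}
Let $p$ be an odd prime and $K/\bQ_p$ a finite extension, with ring of integers $\cO$, uniformizer $\pi$ and residue field $k$ of order $q$. Put $S=\on{Spec}\cO$, with closed point $s$. We write $G_K\supset I_K\supset P_K$ for the Galois, inertia and wild inertia groups, and $\Fr$ for a geometric Frobenius. Fix a prime $\ell\ne p$ and an isomorphism $\overline\bQ_\ell\simeq\mathbb C$.

Let $\psi$ be a character of $K/\cO$ that is nontrivial on $\pi^{-1}\cO$. For a virtual $\ell$-adic representation $V$ of $G_K$, let $\dimtot V=\dim V+\on{Sw}V$. Let $\eps_0(V)=\eps_0(V,\psi,dx)$ be Deligne's local constant \cite{Del73}, where $\cO$ has volume $1$ and uniformizers correspond to geometric Frobenii.

\sssec{}
Let $\Wt\simeq W(k)$ be the Witt group of $\cO$-modules $T$ of finite length with a perfect symmetric pairing into $K/\cO$. The normalized Gauss sum is a homomorphism
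$$
\gamma:\Wt\to\{\pm1,\pm i\},\qquad \gamma(T)=|T|^{-1/2}\sum_{y\in T}\psi\bigl(\tfrac12\langle y,y\rangle\bigr).
$$
We also set $\tau=\sum_{t\in k}\psi(t^2/2\pi)$.

\sssec{}
An \emph{arithmetic scheme} is a regular flat projective $S$-scheme $X$ of pure relative dimension $n$. We denote by $Z\subset X_s$ the locus where $X\to S$ is not smooth, and put
$$
V(X)=(-1)^n\bigl[R\Gamma(X_{\bar s},R\Phi\,\Ql)\bigr],\qquad
\mu(X)=\deg\bigl(c^X_{n+1,X_s}(\Omega^1_{X/S})\cap[X]\bigr).
$$
The conductor formula \cite{BP24,BP25} reads
\begin{equation}\label{eq:bloch}
\dimtot V(X)=\mu(X).
\end{equation}

\ssec{The refined conductor formula}

\sssec{}
The number $\mu(X)$ is the Euler characteristic of a Koszul complex supported on $Z$. After a twist this complex is self-dual, so its middle cohomology defines the \emph{quadratic Bloch class}
$$
e(X)\in\Wt .
$$
The construction is in Section \ref{sec:class}. If $Z$ is finite, $e(X)$ is the sum of the Milnor algebras with their residue pairings.

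\begin{unconj}[Refined conductor formula]
For every arithmetic scheme $X$, with $\mu=\mu(X)$,
\begin{equation}\label{eq:main}
\eps_0\bigl(V(X)\bigr)=(-\tau)^{n\mu}\,q^{\mu/2}\,\gamma\bigl(e(X)\bigr).
\end{equation}
\end{unconj}

Taking absolute values in \eqref{eq:main} gives \eqref{eq:bloch}, by Lemma \ref{lem:unip}. Our main results are the following.

\begin{mainthm}\label{thm:A}
Formula \eqref{eq:main} holds if $n$ is even.
\end{mainthm}

\begin{mainthm}\label{thm:B}
Formula \eqref{eq:main} holds, for every $n$, if $X$ is the zero locus of a regular section of a vector bundle on a smooth projective $S$-scheme. In particular it holds for hypersurfaces in such schemes.
\end{mainthm}

\begin{mainthm}\label{thm:C}
Formula \eqref{eq:main} holds if $n=1$.
\end{mainthm}

\begin{uncor}[Root numbers of Jacobians]
Let $X$ be any regular proper flat model of a smooth projective geometrically connected curve over $K$. Let $h$ be the number of irreducible components of $X_s$. The local root number of the Jacobian of $X_K$ is
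$$
(-1)^{h-1}\,\bigl(-\tau/\sqrt q\bigr)^{\mu(X)}\,\gamma\bigl(e(X)\bigr).
$$
\end{uncor}

\begin{rmk}
The closest earlier results are these.
\begin{itemize}
\item For $n=0$, the formula follows from Serre's theorem on trace forms \cite{Ser84} and Deligne's theorem on orthogonal root numbers \cite{Del76}.
\item For isolated singularities in equal characteristic, the analogous formula is due to Takeuchi \cite{Tak20}. It is the model for \eqref{eq:main}.
\item For even $n$, Saito conjectured a relation between the Stiefel--Whitney classes of $\ell$-adic and de Rham cohomology. He proved it, among other cases, for special fibers with ordinary double points \cite{Sai12}. Proposition \ref{prop:generic} is the version for root numbers that we need.
\item Root numbers of elliptic curves for odd $p$ were computed by Rohrlich and Kobayashi \cite{Roh96,Kob02}. In higher genus, see Bisatt \cite{Bis19} for tame reduction, and \cite{Bis21,Mel21} for certain wild families.
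\end{itemize}
\end{rmk}

\begin{rmk}
We do not prove the conjecture for odd $n\ge3$ when $X$ is not a zero locus. We do not treat $p=2$ or nonprojective $X$. Formula \eqref{eq:bloch} is an input to our proofs.
\end{rmk}

\ssec{The method}

\sssec{}
For even $n$ the cohomology is orthogonal. Its root number is then a characteristic class of the generic fiber, which we compute by algebraic cobordism.

For odd $n$ the cohomology is symplectic and this fails. The classical remedy in singularity theory is to replace $f=0$ by $f=z^2$. We compute the effect of this operation on $\eps_0$ in mixed characteristic, using the tubes of Abbes--Saito \cite{AS02} and the moduli of untilts \cite{FS21}.

\sssec{}
If $X=\{F=0\}$, the equation $F=z^2$ makes no global sense unless $\cO(X)$ is a square. One can only form $F=bz^2$ for an auxiliary section $b$, and $b$ vanishes somewhere on $Z$ when $\dim Z>0$. We show that this construction proves something else: the ratio of the two sides of \eqref{eq:main} does not change when $X$ is replaced by a general double cover. After $r$ such covers the quadratic Bloch class is zero, and the local constant is congruent to $1$ modulo $2^{r-n-1}$. Letting $r$ grow gives Theorem \ref{thm:B}.

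\ssec{Structure of the paper}
\begin{itemize}
\item Section \ref{sec:prelim} collects facts on local constants, sheaves and Witt groups.
\item Section \ref{sec:class} constructs $e(X)$.
\item Section \ref{sec:even} proves Theorem \ref{thm:A}.
\item Section \ref{sec:square} compares $f$ with $f-z^2$.
\item Section \ref{sec:covers} studies towers of double covers.
\item Section \ref{sec:odd} proves Theorems \ref{thm:B} and \ref{thm:C} and the corollary.
\end{itemize}

\section{Preliminaries and notation}\label{sec:prelim}

\ssec{Conventions}

\sssec{}
The \emph{defect} $\delta(X)$ is the left side of \eqref{eq:main} divided by the right side. The traces of the Weil group on $V(X)$ are rational and independent of $\ell$ \cite{Och99}. Hence $\delta(X)$ is independent of $\ell$, and \emph{from now on $\ell=2$}.

\sssec{}
In an identity between Witt classes, $\pm$ denotes a sign that depends only on the ranks and dimensions involved. A \emph{universal constant} is a product of powers of $-1$, $\leg{-1}$ and $\leg2$, with exponents that depend only on these ranks and dimensions. One example will determine all such constants (Lemma \ref{lem:node}).

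\ssec{Local constants}

\sssec{}\label{sssec:eps}
We use the following facts from \cite[\S\S4--6]{Del73}. Over a finite extension $L$ of $K$ we take the character $\psi_L=\psi\circ\Tr_{L/K}$.
\begin{enumerate}
\item The constant $\eps_0$ is multiplicative. It is inductive in dimension $0$, and in every dimension for unramified extensions. If $U$ is unramified, then $\eps_0(U)=\det(-\Fr|U)$ and
$$\eps_0(V\otimes U)=\eps_0(V)^{\dim U}\det(\Fr|U)^{\dimtot V}.$$
\item It is an $\ell$-adic unit, and it is equivariant in the pair $(V,\psi)$ under $\on{Gal}(\overline\bQ_\ell/\Ql)$. Replacing $\psi$ by $\psi(u\,\cdot)$, with $u\in\cO^\times$, multiplies it by $\det V(u)$.
\item Let $V^u$ be the part of $V$ on which $I_K$ is unipotent. Put $\eps'(V)=\eps_0(V)/\det(-\Fr|V^u)$. Then
$$\eps'(V)\,\eps'(V^\vee)=\det V(-1)\,q^{\dimtot V-\dim V^u}.$$
\item Let $\chi_u$ be the quadratic character of $K(\sqrt u)$. If $u$ is a uniformizer, then $\eps_0(\chi_u)=\sum_{t\in k}\psi(-t^2/u)$.
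\item Let $\omega$ be a character of $L^\times$ of conductor $a\ge2$, with $\omega(1+z)=\psi_L(z/y)$ for $z\in\fm_L^{a-1}$. Then $\eps_0(\omega\kappa)=\kappa(y)\eps_0(\omega)$ for every tame character $\kappa$.
\end{enumerate}
We put $\rw(V)=\eps'(V)/|\eps'(V)|$. This is multiplicative, invariant under Tate twists, and trivial on unramified representations.

\ssec{Sheaves with Galois action}

\sssec{}\label{sssec:dec}
Let $T$ be a separated $k$-scheme of finite type. A \emph{Galois sheaf} on $T$ is a constructible $\ell$-adic complex on $T_{\bar k}$ with a compatible continuous action of $G_K$ that is quasi-unipotent on $I_K$. Vanishing cycles are examples.

In the Grothendieck group, every Galois sheaf is an integral combination of objects
$$\Ind_{K'/K}(\rho\boxtimes\cG).$$
Here $K'/K$ is unramified with residue field $k'$, $\rho$ is a representation of $G_{K'}$ with finite image, and $\cG$ is a sheaf on $T_{k'}$. Indeed, after passing to the graded pieces of the monodromy filtration, $I_K$ acts through a finite quotient. One decomposes into isotypic parts and extends each irreducible representation of $I_K$ to its stabilizer in $G_K$.

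\begin{lem}\label{lem:stalks}
Let $\sM$ be an exact endofunctor of the $\ell$-adic representations of the groups $G_{K'}$, for $K'/K$ unramified, that commutes with unramified twists, restriction and induction. Let $\cF,\cF'$ be virtual Galois sheaves with $[\cF'_z]=\sM[\cF_z]$ at every closed point $z$. Then $[R\Gamma_c(T_{\bar k},\cF')]=\sM[R\Gamma_c(T_{\bar k},\cF)]$.
\end{lem}

\begin{proof}
Replace each $\rho$ by $\sM\rho$ in a decomposition of $\cF$. The result has the same stalks as $\cF'$, and its cohomology is $\sM[R\Gamma_c(T_{\bar k},\cF)]$. By Grothendieck's trace formula, the stalks determine the traces on cohomology of all Weil group elements of positive degree. These traces determine a virtual representation.
\end{proof}

\begin{lem}\label{lem:cong}
Let $\cF$ be a Galois sheaf on $T$ with coefficients in $\bQ_2$. Let $T'\to T$ be a torsor under $G=(\bZ/2)^t$, and put $V'=[R\Gamma_c(T'_{\bar k},\cF)]$. Then $2^t$ divides $\dimtot V'$, and $\eps_0(V')$ is congruent modulo $2^t\overline\bZ_2$ to a root of unity of odd order.
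\end{lem}

\begin{proof}
Put $V=[R\Gamma_c(T_{\bar k},\cF)]$. We claim that $\dimtot V'=2^t\dimtot V$ and $\eps_0(V')\equiv\eps_0(V)^{2^t}\pmod{2^t}$. This suffices, because $\eps_0(V)$ is a unit in the unramified extension $\bQ_2(\mu_{p^\infty})$ by \ref{sssec:eps}(2).

By \ref{sssec:dec} and \ref{sssec:eps}(1), it is enough to prove the corresponding assertions for the Euler characteristic and the Frobenius determinant of a sheaf $\cG$ on $T$. Choose an integral model of $\cG$ over the integers $R$ of a finite extension of $\bQ_2$. Then $R\Gamma_c(T'_{\bar k},\cG)$ is a perfect complex over the local ring $R[G]$, with derived coinvariants $R\Gamma_c(T_{\bar k},\cG)$. This gives the assertion on Euler characteristics.

Let $u\in R[G]^\times$ be the determinant of $\Fr$. We must show $N_{R[G]/R}(u)\equiv\on{aug}(u)^{2^t}\pmod{2^t}$. Take the norm one factor $\bZ/2=\langle\sigma\rangle$ at a time. We have $N(x+y\sigma)=x^2-y^2\equiv(x+y)^2\pmod2$. For $i\ge1$, both the norm and squaring take an element congruent to $1$ modulo $2^i$ to one congruent to $1$ modulo $2^{i+1}$. The congruence follows by induction on $t$.
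\end{proof}

\ssec{Witt groups}

\sssec{}
For a regular separated scheme $Q$ over $\bZ[1/2]$, let $W^i_Z(Q,\cL)$ be Balmer's Witt group with support in $Z$ and duality twisted by $\cL$. We use localization, d\'evissage, homotopy invariance and invariance under completion along $Z$ \cite{Bal05,Gil03}. We also use proper push-forward, which is compatible with boundary maps and satisfies the projection formula \cite{CH11}.

We have $W^1_s(S)=\Wt$. The boundary $\partial:W(K)\to\Wt$ sends a form to $\Lambda^\vee/\Lambda$, for any integral lattice $\Lambda$. If $T$ has length $m$ and $u\in\cO^\times$, then $\gamma(\langle u\rangle T)=\leg u^m\gamma(T)$.

\sssec{}
Let $\phi$ be a section of a vector bundle $E$ of rank $r$ on $Q$, with zero set $Z$. The Koszul complex $\Lambda^\bullet E^\vee$ with its wedge pairing defines the Euler class
$$\cK(E,\phi)\in W^r_Z(Q,\det E^\vee),$$
as in \cite{BW23}. Below, exterior powers carry the wedge pairing and sit in their Koszul degree.

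\begin{lem}\label{lem:koszul}
\begin{enumerate}
\item If $r=2j$, the image of $\cK(E,\phi)$ in $W^r(Q,\det E^\vee)$ is $\pm[\Lambda^jE^\vee]$.
\item If $r=2j+1$, then $\cK(E,\phi)$ is, up to sign, the boundary of the class $[\Lambda^j(E/\phi)^\vee]$ on $Q\smallsetminus Z$.
\item Let $0\to E'\to E\to E''\to0$ be exact. Suppose that the image of $\phi$ in $E''$ is a regular section with regular zero scheme $Q'$. Then $\cK(E,\phi)$ is, up to sign, the push-forward of $\cK(E'|_{Q'},\phi)$.
\end{enumerate}
The signs depend only on the ranks.
\end{lem}

\begin{proof}
In (1), the terms $\Lambda^i$ with $i<j$ form an isotropic subcomplex, whose reduction is the middle term. In (2), the terms with $i\le j$ form a Lagrangian subcomplex $\cK'$. The Koszul complex is therefore the cone of a symmetric map from the shifted dual of $\cK'$ to $\cK'$. Outside $Z$, the complex $\cK'$ resolves $\Lambda^j(E/\phi)^\vee$ and this map gives the wedge pairing. That is the definition of the boundary. In (3), restriction is a quasi-isomorphism of differential graded algebras. It respects the traces by the fundamental local isomorphism for $Q'\subset Q$.
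\end{proof}

\section{The quadratic Bloch class}\label{sec:class}

\ssec{Construction}

\sssec{}
Embed $X$ with codimension $m\ge1$ in a smooth $S$-scheme $P$, with conormal bundle $\mathcal C$. Let $Q\to X$ be the bundle of lines in $\mathcal C$. The map $\cO(-1)\to\mathcal C\to\Omega^1_{P/S}$ is a section $\phi$ of $E=\Omega^1_{P/S}(1)$ on $Q$. The rank $n+m$ of $E$ equals $\dim Q$, and adjunction gives
\begin{equation}\label{eq:orient}
\omega_{Q/S}\otimes\det E\simeq\omega_{X/S}^{\otimes2}\otimes\cO(n).
\end{equation}

\sssec{}\label{sssec:triv}
Let $z\in Z$ be a closed point. Since $X$ is regular, the kernel of $\mathcal C\to\Omega^1_{P/S}$ at $z$ is a line. It has a distinguished generator, the class of an equation $f$ with $f\equiv\pi\pmod{\fm_{P,z}^2}$. So the zero set of $\phi$ maps homeomorphically onto $Z$, and we identify the two.

The $q$-th powers of these generators trivialize $\cO(-q)$ on $Z_{\rm red}$. To see this, choose locally an $\cO$-linear lift $\varphi$ to $P$ of the $q$-Frobenius. The map $f\mapsto(\varphi(f)-f^q)/\pi$ induces a Frobenius-linear form on $\mathcal C|_{X_s}$, and its value at $z$ on the distinguished generator is $1$.

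Thus $\cO(1)$ is trivialized on the perfection of $Z$. Square roots of a line bundle form a $\mu_2$-gerbe, and $p$ is odd. By topological invariance of the \'etale site, we get a distinguished square root $\cO(1/2)$ on the formal completion of $Q$ along $Z$.

\sssec{}
By \eqref{eq:orient}, the complex $\cK=\Lambda^\bullet E^\vee\otimes\omega_{X/S}\otimes\cO(n/2)$ has a perfect symmetric pairing into $\omega_{Q/S}[n+m]$. By Grothendieck duality, $H^i(Q,\cK)$ and $H^{-i}(Q,\cK)$ are finite modules in perfect duality with values in $K/\cO$. We define
$$
e(X)=\pm[H^0(Q,\cK)]\in\Wt ,
$$
with the sign fixed as follows. At an isolated point of $Z$, write $X$ as a hypersurface $f(x_0,\dots,x_n)=0$ with $f\equiv\pi\pmod{\fm^2}$. By Lemma \ref{lem:koszul}(3), this point contributes its Milnor algebra with the pairing
$$
(a,b)\mapsto\on{Res}\begin{bmatrix}ab\,dx_0\cdots dx_n\\ f,\ \partial_0f,\dots,\partial_nf\end{bmatrix}\in K/\cO,
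$$
up to a sign that depends only on $(n,m)$. We normalize $e(X)$ so that this sign is $+$. In particular, if $f$ is the sum of $\pi$ and a nondegenerate quadratic form with Hessian determinant $\Delta$, the contribution is $k$ with the pairing $ab/\pi\Delta$.

\sssec{}\label{sssec:props}
The class $e(X)$ does not depend on the embedding. Indeed, Lemma \ref{lem:koszul}(3) compares $X\subset P$ with $X\subset P\times_SP'$, and the normalization makes the resulting sign $+$.

The Euler characteristic of $\cK$ is the degree of the localized top Chern class of $(E,\phi)$. By the Thom--Porteous formula \cite[Chapter 14]{Ful98}, this degree is $\mu(X)$. Hence $e(X)$ has length congruent to $\mu(X)$ modulo $2$.

Replacing $\pi$ by $u\pi$ multiplies $e(X)$ by $\langle u^n\rangle$ and $\tau$ by $\leg u$. So the right side of \eqref{eq:main} does not depend on $\pi$. We fix a nontrivial character $\psi_0$ of $\mathbb F_p$ and choose $\pi$ so that
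\begin{equation}\label{eq:psi}
\psi(t/\pi)=\psi_0(\Tr_{k/\mathbb F_p}t)\qquad(t\in k).
\end{equation}

\ssec{Two computations}

\begin{lem}\label{lem:node}
Let $X\subset\bP^{n+1}_S$ be the quadric $\pi y^2+g(x_0,\dots,x_n)=0$, where $g$ is nondegenerate over $\cO$. Then $\mu(X)=1$ and $\delta(X)=1$.
\end{lem}

\begin{proof}
Let $\Delta$ be the Hessian determinant of $g$. The right side of \eqref{eq:main} is $(-1)^n\tau^{n+1}\leg\Delta$, and $\tau^2=\leg{-1}q$. The representation $V(X)$ is the reduced cohomology of the affine quadric $g=-\pi$ \cite[XII, XV]{SGA7}.

For odd $n$ it is unramified, with Frobenius eigenvalue $\bigl(\leg{-1}q\bigr)^{(n+1)/2}\leg\Delta$. For $n=2j$ it is $\chi_u(-j)$, where $u=(-1)^{j+1}2\pi\Delta$. Apply \ref{sssec:eps}(1) and (4).
\end{proof}

For $Y$ smooth and projective of dimension $2j$ over a field of characteristic $0$, let $h(Y)$ be the Witt class of the cup product on $H^{2j}_{\rm dR}(Y)$. The Hodge filtration gives $h(Y)=\pm[H^j(Y,\Omega^j)]$.

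\begin{lem}\label{lem:bdry}
If $n=2j$, then $e(X)=\pm\partial h(X_K)$. The same holds over a discrete valuation ring of residue characteristic $0$.
\end{lem}

\begin{proof}
No square root is needed to define $e(X)$ in this case. Take $m=2i+1$. On $Q_K$ there is an exact sequence
$$0\to T_{Q/X}\to E/\phi\to\Omega^1_X(1)\to0.$$
It gives a self-dual filtration of $\Lambda^{i+j}(E/\phi)^\vee\otimes\omega_X(j)$ with middle piece $\Omega^j_X\otimes\Omega^i_{Q/X}$. The middle cohomology of this piece is $H^j(X_K,\Omega^j)$. Now push Lemma \ref{lem:koszul}(2) forward to $S$.
\end{proof}

\section{Even relative dimension}\label{sec:even}

In this section we compute the root number of the generic fiber and then account for the unipotent vanishing cycles.

\ssec{The generic fiber}

We write $H^*(Y)$ for the alternating sum of the $\ell$-adic cohomology groups of $Y_{\bar K}$. If $Y$ is smooth and projective of odd dimension, Poincar\'e duality shows that $\det H^*(Y)$ is unramified. By \ref{sssec:eps}(3), we then have $\rw(H^*(Y))^2=1$.

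\begin{prop}\label{prop:generic}
For $Y$ smooth and projective of dimension $2j$ over $K$,
$$\rw(H^*(Y))=\gamma\bigl((-1)^{j+1}\partial h(Y)\bigr).$$
\end{prop}

\begin{proof}
Let $d(Y)$ be the ratio of the two sides. We show $d(Y)=1$ by induction on $j$.

\step1 Let $sw$ and $hw$ be the Stiefel--Whitney and Hasse--Witt classes of \cite[\S1]{Sai12}, with values in $1+H^1+H^2$ (coefficients $\bZ/2$). For an orthogonal representation $H$ of $G_K$ over $\overline\bQ_\ell$, the number $\rw(H)$ depends only on $sw(H)$.

For finite image this is Deligne's theorem \cite{Del76}. In general, let $U\subset H$ be an isotropic subrepresentation. Passing from $U^\perp/U$ to $H$ multiplies $\rw$ by $\det U(-1)$. It adds to $sw_2$ the obstruction to extracting a square root of $\det U$ \cite[Lemma 1.1]{Sai12}, and the invariant of this obstruction is also $\det U(-1)$. So $U\oplus U^\vee$ can be replaced by $\chi\oplus\chi^{-1}$ with $\chi$ of finite order. If $U$ is maximal, $U^\perp/U$ is a sum of irreducible orthogonal representations, and these have finite image.

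For a form $B=\langle u_1,\dots,u_r\rangle$, the representation $\bigoplus\chi_{u_i}$ has $sw=hw(B)$. By \ref{sssec:eps}(4) it has $\rw=\gamma(\partial\langle2\rangle B)^{-1}$. Therefore $\rw(H)\gamma(\partial\langle2\rangle B)$ depends only on $sw(H)/hw(B)$.

\step2 Let $Y=\{F=0\}$ be a smooth divisor in a smooth projective $K$-variety $T$ of dimension $2j+1$. Let $A=\{a=0\}$ be a smooth divisor transverse to $Y$, with $Y+A$ very ample. Let $Y_\infty=\{b=0\}$ be a general member of $|Y+A|$. Consider the pencil $Y_t=\{Fa+tb=0\}$. Over $\bP^1\smallsetminus\{0\}$ its total space is smooth, and each singular fiber has a single ordinary double point.

Over $K(t)$, let $H$ be the middle cohomology twisted by $j$, and let $B$ be the middle de Rham form multiplied by $(-1)^j2$. At a nonzero critical value, the Picard--Lefschetz formula gives $H=\chi_u\perp H'$, with $u$ a uniformizer and $H'$ unramified. Lemma \ref{lem:bdry} and the value of $u$ given in Lemma \ref{lem:node} show that $\partial B=\pm\partial\langle u\rangle$. The sign is $+$: on a quadric, the difference of the two rulings has square $(-1)^j2$, and Galois acts on it by $\chi_u$. Hence $B=\langle u\rangle\perp B'$ with $B'$ unimodular.

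It follows that $sw(H)/hw(B)$ is unramified on $\bP^1\smallsetminus\{0\}\simeq\mathbb A^1$. It is therefore constant.

\step3 Near $t=0$, blow up the ideal $(a,t)$. We get a semistable family with special fiber $Y\cup A'$ and double locus $D=Y\cap A$. Here $A'$ is the blow-up of $A$ along $D\cap Y_\infty$. Restricted to $G_K$ by a choice of roots of $t$, the nearby cohomology is
$$H^*(Y)+H^*(A')-H^*(D)-H^*(D)(-1).$$
Its root number is $\rw(H^*(Y))\rw(H^*(A'))$, since $\dim D$ is odd.

The bundle of relative logarithmic $j$-forms is self-dual with values in the dualizing sheaf. So over $K((t))$ the class $h(Y_t)$ comes from $K$. It is computed by the restriction $\cG$ of this bundle to $Y\cup A'$. Put $\cG_0=\Omega_Y^j\oplus\Omega^j_{A'}$.

Locally the special fiber is $xy=0$, with structure sheaf $R$ and normalization $\tilde R$. In the usual basis of logarithmic forms, $\cG$ has coefficients in $R$. The coefficients of $\cG_0$ lie in $(x,y)$ for basis elements containing $dx/x$, and in $\tilde R$ for the others. Hence $\cG\cap\cG_0$ and $\cG+\cG_0$ are Cohen--Macaulay and dual to each other. So $\cG\cap\cG_0$ is a Lagrangian in $\cG\perp-\cG_0$, and $h(Y_t)=h(Y)+h(A')$.

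The cohomology of $Y_t$ outside the middle degree is constant, by weak Lefschetz. Comparing $t=0$ with $t=\infty$ by Steps 1 and 2 gives $d(Y_\infty)=d(Y)d(A')$. We also have $h(A')=h(A)-h(D\cap Y_\infty)$, so $d(A')=d(A)d(D\cap Y_\infty)=d(A)$ by induction. (For $j=0$ the center is empty.) Thus
\begin{equation}\label{eq:lin}
d(Y_\infty)=d(Y)\,d(A).
\end{equation}

\step4 Let $Y_1,Y_2,Y_3$ be smooth divisors in $T$ with $Y_3$ linearly equivalent to $Y_1+Y_2$. Add a general, sufficiently ample $A$ and apply \eqref{eq:lin} three times. This gives $d(Y_3)=d(Y_1)d(Y_2)$. Moreover $d=1$ on a $\bP^1$-bundle over a variety of odd dimension, since $\rw=1$ and $h=0$ there.

So $d$ respects the double point relations. By Levine--Pandharipande \cite[Theorem 1]{LP09} it factors through the algebraic cobordism group $\Omega_{2j}(K)$. By Levine--Morel \cite{LM07} this group is generated by products of projective spaces and Milnor hypersurfaces. These have smooth projective models, so $\rw=1$ and $\partial h=0$ for them.
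\end{proof}

\ssec{Proof of Theorem \ref{thm:A}}

\begin{lem}\label{lem:unip}
For $V=V(X)$ we have $|\eps_0(V)|=q^{(n+1)\dimtot V/2}$. If $n$ is even, then $\eps_0(V)=|\eps_0(V)|\,\rw(V)$.
\end{lem}

\begin{proof}
The complex $R\Psi\,\Ql[n]$ is perverse and self-dual under the cup product \cite[\S4]{Ill94}. Hence $V-V^u$ is its own dual up to the twist by $n$. By \ref{sssec:eps}(3),
$$|\eps'(V)|=q^{(n+1)(\dimtot V-\dim V^u)/2}.$$

Let $i$ and $j$ be the inclusions of the special and generic fibers, over the strict henselization of $S$. Since $X_s$ is a local complete intersection, $\Ql[n]$ is perverse on it. By absolute purity its dual is a twist of $i^!\Ql[n+2]$, which is then also perverse. So ${}^pH^n(i^*Rj_*\Ql)=\Ql[n]$.

This sheaf is the kernel of the monodromy logarithm $N$ on the unipotent nearby cycles. The unipotent vanishing cycles are the quotient by it. So they carry the perfect pairing $\langle Nx,y\rangle$, whose symmetry is opposite to that of the cup product. On cohomology we get perfect pairings between degrees $a$ and $2n-a$ with values in $\Ql(-n-1)$. Thus $\det(-\Fr|V^u)=\pm q^{(n+1)\dim V^u/2}$. For even $n$ the pairing in degree $n$ is alternating, and the sign is $+$.
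\end{proof}

\sssec{}
Let $n=2j$. The representations $V(X)$ and $H^*(X_K)$ differ by an unramified one. By \eqref{eq:bloch}, Proposition \ref{prop:generic} and Lemma \ref{lem:unip},
\begin{equation}\label{eq:even}
\eps_0(V(X))=q^{(n+1)\mu(X)/2}\,\gamma\bigl((-1)^{j+1}\partial h(X_K)\bigr).
\end{equation}
By Lemma \ref{lem:bdry}, $\delta(X)=c^{\mu(X)}$ for a universal constant $c$. By Lemma \ref{lem:node}, $c=1$. This proves Theorem \ref{thm:A}. \qed

\section{Adding a square}\label{sec:square}

In this section we compare the stalks of vanishing cycles for $f$ and $f-z^2$. The singularities need not be isolated.

\ssec{The statement}

\sssec{}
Call $f\in\cO[[x_1,\dots,x_N]]$ \emph{admissible} if it is the germ of a function on a smooth $S$-scheme, is not divisible by $\pi$, and satisfies $f\equiv\pi\pmod{\fm^2}$. Let $\Psi^i(f)$ be the stalk at the origin of the nearby cycles of $\{f=0\}$. Put $\Phi(f)=\sum(-1)^i[\Psi^i(f)]-1$.

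Let $C$ be the completed algebraic closure of $K$, with $v(\pi)=1$, and let $B_C$ be the open unit ball. By Berkovich \cite[Corollary 3.5]{Ber96}, $\Psi^i(f)$ is the cohomology of $\{f=0\}\subset B_C$. In particular it depends only on the $\cO$-algebra $\cO[[x]]/(f)$.

\begin{thm}\label{thm:square}
There is a functor $\sM$ as in Lemma \ref{lem:stalks} such that:
\begin{enumerate}
\item $\Phi(f-z^2)=-\sM\Phi(f)$ for every admissible $f$, over any finite unramified extension of $K$;
\item $\dimtot\sM V=\dimtot V$ and $\eps_0(\sM V)=g^{\dimtot V}\eps_0(V)$, where $g=-\sum_{t\in k}\psi(-t^2/\pi)$.
\end{enumerate}
\end{thm}

\ssec{Tubes}

\sssec{}
In this subsection $K$ may also be a local field of characteristic $p$. The coefficient ring is $\Lambda=\bZ_\ell[\mu_p]/\ell^m$; the $\ell$-adic statements follow in the limit. For rational $r>1$, let $G^r$ be the ramification group of classical upper index $r-1$. Put
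$$T_r(f)=\{v(f)\ge r\}\subset B_C.$$
For a function $\varphi$ with $|\varphi|\le1$, let $\AS(\varphi)$ be the rank one sheaf given by $w^p-w=\varphi$ and $\psi_0$. It depends only on the reduction of $\varphi$. Our convention is that over a finite field its trace function is $\psi_0\circ\Tr\circ\,\varphi$.

\begin{prop}\label{prop:tubes}
For $c\in C$ with $v(c)\ge-r$ there is a subfunctor $V\mapsto V_{r,c}$ of the identity on finite continuous $\Lambda[I_K]$-modules, with the following properties.
\begin{enumerate}
\item For admissible $f$, restriction to $\{f=0\}$ is an isomorphism
$$H^i(T_r(f),\AS(cf))\simeq\Psi^i(f)_{r,c}.$$
\item $V_{r,0}=V^{G^r}$. If $v(c)=-r$, then $V_c:=V_{r,c}$ is zero or is the isotypic part of a nontrivial character $\theta_c$ of $G^r/G^{r+}$ that does not depend on $V$.
\item $V=V^{P_K}\oplus\bigoplus_cV_c$, where $c$ runs over the classes in $C^\times/(1+\fm_C)$ with $v(c)<-1$. For a $G_K$-module, $\sigma V_c=V_{\sigma c}$.
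\end{enumerate}
\end{prop}

\begin{proof}
We may replace $K$ by the completion of its maximal unramified extension. The equivariance in (3) will follow by transport of structure from \eqref{eq:theta} below.

\step1 We work with v-sheaves on affinoid perfectoid spaces $\on{Spa}(R,R^+)$ over $C^\flat$. We use two facts from \cite[\S\S14--17]{Sch17}. The v-cohomology of a rigid space with finite locally constant coefficients is its \'etale cohomology. For coefficients prime to $p$, direct images under qcqs maps agree with the \'etale ones and commute with base change.

Call a map $a$ \emph{acyclic} if $\Lambda\simeq Ra_*\Lambda$. This property is v-local on the target and stable under base change. Pull-back by such a map preserves the cohomology of local systems. The closed disc $R\mapsto R^+$ is acyclic over any base. So a map is acyclic if, locally on the target, it has a section and a fiberwise contraction onto that section parametrized by the disc.

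\step2 Let $A(R)=W_\cO(R^+)$ be the ring of ramified Witt vectors; in characteristic $p$ this is $R^+[[\pi]]$. Its elements are the sums $\sum[a_i]\pi^i$. Let $\fn(R)$ be the ideal where $a_0$ is topologically nilpotent. An element of $\fn(R)$ is \emph{primitive} if $a_1\in(R^+)^\times$. Untilts of $R$ over $\cO$ correspond to ideals generated by a primitive element $\xi$, through $R^{\sharp+}=A(R)/\xi$ \cite[II.1]{FS21}. The untilt over $C$ is given by $\xi_0=\pi-[\varpi]$, where $\varpi^\sharp=\pi$.

Let $\mathbb D(R)=\fn(R)^N$. For $x\in\mathbb D(R)$, both $f(x)$ and $\xi_0$ are congruent to $\pi$ modulo $\pi^2$ in $W_\cO(R^+/R^{\circ\circ})$. In particular $f(x)$ is primitive. This is where regularity is used. We get maps
$$
B_C^\diamond\xleftarrow{\ \alpha\ }\mathbb D\xrightarrow{\ \beta\ }\on{Spd}\bigl(\cO[[x]]/f\bigr)\times\on{Spa}C^\flat .
$$
Here $\alpha(x)=x\bmod\xi_0$, and $\beta(x)$ is the untilt $A(R)/f(x)$ with the point $x\bmod f(x)$. Products are over the residue field. A fiber of either map is the set of all lifts to $A(R)^N$ of a given point modulo a primitive element $\xi$. For $\beta$, this holds because a primitive multiple of $\xi$ generates $(\xi)$. The homotopy $x_0+[t](x-x_0)$ contracts such a fiber. So $\alpha$ and $\beta$ are acyclic.

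Choose $b\in C^\flat$ with $v(b^\sharp)=r$. Let $U_r$ be the sheaf of untilts $(\xi)$ with $\xi_0\in(\xi,[b])$. It lies over $\on{Spd}K$ because $r>1$, and it contains the point $(\xi_0)$. If $f(x)=a\xi_0+[b]y$, the congruences above force $a\in1+\fn(R)$. The same holds with $f(x)$ and $\xi_0$ exchanged. Writing $Y=\{f=0\}\subset B_K$, we get
$$\alpha^{-1}T_r(f)=\beta^{-1}\bigl(Y^\diamond\times_{\on{Spd}K}U_r\bigr).$$
On this sheaf the functions $\alpha^*(f/b^\sharp)$ and $-\beta^*(\xi_0/[b])$ have the same reduction. Put $\cE_c=\AS(-\overline{cb^\sharp}\cdot\xi_0/[b])$ on $U_r$. Then
\begin{equation}\label{eq:corr}
R\Gamma(T_r(f),\AS(cf))\simeq R\Gamma\bigl(Y^\diamond\times_{\on{Spd}K}U_r,\cE_c\bigr).
\end{equation}
This is compatible with restriction to $Y_C$, since $\alpha=\beta$ where $f(x)\in(\xi_0)$.

\step3 Let $M\neq K$ be a finite separable totally ramified extension. Let $E$ be the minimal polynomial of a uniformizer $\pi_M$, scaled so that $E(0)=\pi$. It is admissible. The tube $T_r(E)$ is a disjoint union of closed discs, and the roots of $E$ in each disc form one $G^r$-orbit \cite[\S3]{AS02}.

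Let $t$ be a coordinate on the disc through $\pi_M$, vanishing at $\pi_M$. The group $G^r$ acts on the reduction $\mathbb A^1$ by translations, through a finite subgroup $H\subset\bar k$. Two roots have the same reduction exactly when they are conjugate under $G^{r+}$. So $E/b^\sharp$ reduces to an additive polynomial $\bar E=\sum e_it^{p^i}$ with zero set $H$.

Put $\bar c=\overline{cb^\sharp}$. Then $\AS(\bar c\bar E)\simeq\AS(\lambda t)$, where $\lambda=\sum(\bar ce_i)^{1/p^i}$. If $\lambda\ne0$, the disc has no cohomology. If $\lambda=0$, there is a unique additive polynomial $w$ with $w^p-w=\bar c\bar E$. The cohomology of the disc is then $\Lambda$ in degree $0$, and a generator restricts to the function $\psi_0(-w)$ on the roots. The group $G^r$ acts on this function by
\begin{equation}\label{eq:theta}
\sigma\mapsto\psi_0\bigl(w(\sigma\pi_M)-w(\pi_M)\bigr).
\end{equation}

The equation $\lambda=0$ has $|H|$ solutions $\bar c$, and $\bar c\mapsto w|_H$ is additive. This map is injective. Indeed, if $w|_H=0$, then $w^{p^i}=u\circ\bar E$ for some $i$ and some additive $u$. Then $u^p-u=(\bar cT)^{p^i}$, which forces $\bar c=0$. Hence every character of $H$ occurs for exactly one $\bar c$.

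\step4 Suppose that $V$ factors through $\Gamma=\on{Gal}(M/K)$. Apply \eqref{eq:corr} to $E$. By Step 3, the components of the $\Gamma$-torsor $\on{Spd}M\times_{\on{Spd}K}U_r$ over $U_r$ have as stabilizer the $p$-group $\Gamma^r$. On each component the cohomology of $\cE_c$ is $0$, or $\Lambda$ in degree $0$.

By Hochschild--Serre, $R\Gamma(U_r,V\otimes\cE_c)$ is concentrated in degree $0$. Evaluation at $(\xi_0)$ identifies it with zero or with a $G^r$-isotypic part of $V$. We call this submodule $V_{r,c}$. For the regular representation it was computed in Step 3, and there $H=\Gamma^r/\Gamma^{r+}$. This proves (2) and (3), with $\theta_c$ given by \eqref{eq:theta}.

Finally, $Y$ is an increasing union of affinoids with finite geometric cohomology \cite{Ber15}. The limit $\Psi^i(f)$ is finite, so the inverse system is pro-constant. Hence the higher direct images of $\Lambda$ under $Y^\diamond\to\on{Spd}K$ are the local systems $\Psi^i(f)$. The Leray spectral sequence over $U_r$ degenerates, and \eqref{eq:corr} gives (1).
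\end{proof}

\ssec{The wild part}

\sssec{}\label{sssec:kappa}
Let $v(c)=-r<-1$, and let $G_c\subset G_K$ be the stabilizer of the class of $c$. The cohomology of $\AS(-cz^2)$ on the disc $\{|cz^2|\le1\}$ is a character $\kappa_c$ of $G_c$, placed in degree $1$. Suppose that $c\in L$, where $L/K$ is finite with residue field $k_L$. The substitution $t=\sqrt{-c}\,z$ shows that $\kappa_c|_{G_L}$ is the product of $\chi_{-c}$ and the unramified character $\Fr\mapsto-\sum_{t\in k_L}\psi_0(\Tr t^2)$. We define
$$\sM^{\rm w}V=\bigoplus_cV_c\otimes\kappa_c ,$$
with its natural $G_K$-action. The characters $\kappa_c$ are tame, so $\sM^{\rm w}$ preserves the total dimension of the wild part.

\begin{lem}\label{lem:wild}
There is a $G_K$-equivariant family of isomorphisms $\Psi^{i+1}(f-z^2)_c\simeq\Psi^i(f)_c\otimes\kappa_c$.
\end{lem}

\begin{proof}
The projection $\rho:T_r(f-z^2)\to B_C$ is quasi-compact. Consider a geometric point of rank one with $|cf|>1$. The fiber over it consists of two discs, on each of which $c(f-z^2)$ is a coordinate. So $R\rho_*\AS(c(f-z^2))$ vanishes there.

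This complex is overconvergent \cite[\S8.2]{Hub96}. Hence it is the direct image of its restriction to $T_r(f)$, as one checks at points of rank one. The preimage of $T_r(f)$ is $T_r(f)\times\{|cz^2|\le1\}$, and the sheaf on it is $\AS(cf)\boxtimes\AS(-cz^2)$. Apply the K\"unneth formula and Proposition \ref{prop:tubes}(1).
\end{proof}

\begin{lem}\label{lem:cft}
Let $L/K$ be finite with $G^r\subset G_L\subset G_c$. Let $\omega$ be a character of $G_L$ of finite order and conductor $a$, with $\omega|_{G^r}=\theta_c$. Then the class of $c$ has a representative in $L$, and
$$\omega(1+z)=\psi_L(-cz)\qquad(z\in\fm_L^{a-1}).$$
\end{lem}

\begin{proof}
We may assume that $L/K$ is totally ramified. After an unramified twist, $\omega$ cuts out a totally ramified cyclic extension $M/L$. Take $E$ as in Step 3 above. Write $E=E_1E_2$ with $E_1(y)=N_{M/L}(\pi_M-y)$, and put $\pi_L=E_1(0)$ and $d=E_2(\pi_M)$. Then $v(d)$ is the valuation of the different of $L/K$.

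The disc $D\subset T_r(E)$ through $\pi_M$ contains $p$ roots of $E$, with distinct reductions. They form the orbit of $\pi_M$ under the last nontrivial ramification group of $M/L$. So $E_2/d$ has reduction $1$ on $D$. By Herbrand's formula \cite[IV, \S3]{Ser79}, the maximum of $|E_1|$ on $D$ is $|\pi_L^a|$. Thus $|cd\pi_L^a|=1$ and $v(c)\in v(L^\times)$. Since the class of $c$ is $G_L$-invariant, we may take $c\in L$.

Let $u\in\fm_L^a$. By Hensel's lemma, $E_1(y)=u$ has a root $y_u\in D\cap M^{\rm ur}$. It is a uniformizer of $L(y_u)$, of norm $\pi_L-u$. Let $\varphi_u\in\on{Gal}(M^{\rm ur}/L)$ be the arithmetic Frobenius that fixes $y_u$. Reciprocity sends $\pi_L-u$ to $\varphi_u^{-1}$, so
$$\omega(1-u/\pi_L)=\omega(\varphi_0\varphi_u^{-1}).$$
The inertia element $\varphi_0\varphi_u^{-1}$ sends $y_u$ to $\varphi_0y_u\in D$, so it comes from $G^r$.

The character $\theta_c$ occurs in the functions on the roots in $D$. By Proposition \ref{prop:tubes}(1), the polynomial $w$ of Step 3 therefore exists. In a coordinate defined over $M$ its coefficients lie in $k$. By \eqref{eq:theta},
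\begin{equation}\label{eq:rec}
\omega(1-u/\pi_L)=\psi_0\bigl(w(y_u)^q-w(y_u)\bigr)=\psi_0\bigl(\Tr_{k/\mathbb F_p}\overline{cdu}\bigr).
\end{equation}

Euler's formulas give $\Tr_{M/L}\frac1{\pi_ME_1'(\pi_M)}=-\frac1{\pi_L}$ and $\Tr_{M/K}\frac1{\pi_ME'(\pi_M)}=-\frac1\pi$. They also give $\Tr_{M/K}(\cO_M/E'(\pi_M))\subset\cO$. Therefore
$$
\Tr_{L/K}(cu/\pi_L)=-\Tr_{M/K}\frac{cdu}{\pi_ME'(\pi_M)}\equiv\frac{\overline{cdu}}\pi\pmod\cO .
$$
By \eqref{eq:psi}, the right side of \eqref{eq:rec} equals $\psi_L(cu/\pi_L)$.
\end{proof}

\begin{lem}\label{lem:wildeps}
If $V^{P_K}=0$, then $\eps_0(\sM^{\rm w}V)=g^{\dimtot V}\eps_0(V)$.
\end{lem}

\begin{proof}
We may assume that $V$ is irreducible and, after an unramified twist, of finite image. Then $V=\Ind_{G_c}^{G_K}V_c$. Apply Brauer induction to $V_c$ and take $\theta_c$-isotypic parts. This reduces us to $V=\Ind_{L/K}\omega$, with $(L,\omega)$ as in Lemma \ref{lem:cft}.

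Now $\sM^{\rm w}V=\Ind_{L/K}(\omega\kappa_c)$. By \ref{sssec:eps}(1) and (5), the ratio of the two constants is $\kappa_c(-1/c)$. We have $\chi_{-c}(-1/c)=(-c,-1)_L$. By \ref{sssec:kappa} and the Davenport--Hasse relation,
$$\kappa_c(-1/c)=g^{[k_L:k]\,v_L(1/c)}=g^{[L:K]r}.$$
Finally $[L:K]r=\dimtot V$.
\end{proof}

\ssec{The tame part}

\sssec{}
The Galois group of $K^\flat=k((\varpi))\subset C^\flat$ is that of $K(\pi^{1/p^\infty})$. So $K$ and $K^\flat$ have the same tame representations. Give $K^\flat$ the additive character attached to $\psi_0$ and $d\varpi$. Corresponding tame representations then have the same $\eps_0$. Indeed, an irreducible one is induced from a character of an unramified extension, and both constants are the same Gauss sum by \eqref{eq:psi}.

\begin{lem}\label{lem:tilt}
Let $\bar f=f\bmod\pi$ and $f^\flat=\varpi+\bar f$. Then $\Psi^i(f)$ and $\Psi^i(f^\flat)$ have isomorphic tame parts.
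\end{lem}

\begin{proof}
Apply Proposition \ref{prop:tubes} with $c=0$ and let $r$ decrease to $1$. The two tame parts are then the cohomology of $\{|f|<|\pi|\}\subset B_C$ and of $\{|f^\flat|<|\varpi|\}\subset B_{C^\flat}$.

Reduction modulo $\xi_0$ and reduction modulo $\pi$ are acyclic, $G_{K^\flat}$-equivariant maps from $\mathbb D$ to the two balls. For $x\in\mathbb D(R)$ with reduction $\bar x$ modulo $\pi$, we have
$$f(x)\in[\bar f(\bar x)]+\pi(1+\fn(R)).$$
So both open sets have the preimage $\{\bar f(\bar x)/\varpi\in-1+R^{\circ\circ}\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:square}]
In characteristic $p$, the vanishing cycles of a sum of functions in separate variables are the local convolution of those of the summands. This is due to Deligne and Fu for isolated singularities, and to Illusie in general \cite[Theorem 4.5]{Ill17}. It gives
$$\Phi(f^\flat-z^2)=-\Phi(f^\flat)*\chi_\varpi,$$
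where $*$ is Laumon's exact local convolution.

The local Fourier transform $\mathfrak F$ is an equivalence onto the representations of slopes less than $1$. It preserves Swan conductors, has $\dim\mathfrak FV=\dimtot V$, and turns $*$ into $\otimes$. The value of $\det\mathfrak FV$ at the standard uniformizer is $(-1)^{\dimtot V}\eps_0(V)$. See \cite[2.4.3, 2.7.2.2, 3.5.1.1]{Lau87}. Hence convolution with $\chi_\varpi$ preserves the decomposition into tame and wild parts. On a tame $V$ it preserves the dimension and multiplies $\eps_0$ by $(-\eps_0(\chi_\varpi))^{\dim V}=g^{\dim V}$.

Put $\sM V=(V^{P_K}*\chi_\varpi)\oplus\sM^{\rm w}V$. This is an exact $G_K$-equivariant functor on representations of $I_K$. So it commutes with unramified twists, restriction and induction. Assertion (1) follows from Lemmas \ref{lem:wild} and \ref{lem:tilt}. Assertion (2) follows from Lemma \ref{lem:wildeps} and the previous paragraph.
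\end{proof}

\section{Towers of double covers}\label{sec:covers}

In this section $P$ is smooth and projective over $S$, of even relative dimension $N=2j$. The arithmetic scheme $X\subset P$ is the divisor of a section $F$ of a line bundle $\cL$, so $n=N-1$ is odd. Let $J\subset\cO_P$ be the ideal generated locally by an equation $f$ of $X$ and its partial derivatives.

\ssec{Transverse divisors}

\sssec{}
Let $\Sigma$ be the blow-up of $X$ along $J$. It is the closure of the conormal directions of $X\smallsetminus Z$ in the projectivized cotangent bundle of $P$. It is flat over $S$, so $\dim\Sigma_s=N-1$.

We call divisors $D_1,\dots,D_r$ on $P$ \emph{transverse} if, for every nonempty $I\subset\{1,\dots,r\}$:
\begin{itemize}
\item $D_I=\bigcap_{i\in I}D_i$ is empty or smooth over $S$ of codimension $|I|$;
\item no point of $\Sigma_s$ is a conormal direction of $D_I$.
\end{itemize}
In that case $X+\sum D_i$ has relative normal crossings outside $Z$.

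\begin{lem}\label{lem:BS}
For transverse divisors and a closed point $z\in X\cap D_I$, the ideal $J^N$ is contained near $z$ in the ideal generated by $f$ and its derivatives along $D_I$.
\end{lem}

\begin{proof}
Use coordinates that include equations of the $D_i$ for $i\in I$. By transversality, the derivatives along $D_I$ generate $J\cO_\Sigma$ near the fiber over $z$. So $J\cO_{X,z}$ is integral over the ideal they generate. The ring $\cO_{X,z}$ is regular of dimension $N$, and the Brian\c con--Skoda theorem \cite{LS81} applies.
\end{proof}

\sssec{}
Put $\nu=2N+2$. By \ref{sssec:triv}, $\cL^q$ has a distinguished trivialization on $Z_{\rm red}$. A $p$-power of it lifts to the infinitesimal thickening $V(J^\nu)$. We fix such a trivialization $\mathbf t$ of $\cL^\kappa$ on $V(J^\nu)$. The exponent $\kappa$ is a power of $p$, hence odd.

\begin{lem}\label{lem:bertini}
Let $\cH$ be sufficiently ample and let $r\ge1$. After an unramified extension of $K$ of odd degree, there are sections
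$$a_i\in\Gamma(P,\cH^2),\qquad b_i\in\Gamma(P,\cL^\kappa\otimes\cH^2),\qquad b_i\equiv\mathbf t\,a_i\pmod{J^\nu}\qquad(1\le i\le r),$$
such that $(a_1,\dots,a_r)$ and each $(a_1,\dots,a_{i-1},b_i)$ define transverse divisors.
\end{lem}

\begin{proof}
The tuples satisfying the congruences form a finite free $\cO$-module. By Serre vanishing every $a_i$ admits a $b_i$. Outside $Z$, the sections vanishing on $V(J^\nu)$ generate $1$-jets. So for each of the listed families, evaluation of $1$-jets is surjective at every point of $P_{\bar s}$.

Smoothness of $D_I$ is then a general condition. For a given point of $\Sigma_{\bar s}$, being conormal to $D_I$ imposes $|I|+(N-|I|)=N>\dim\Sigma_s$ conditions. Thus the good tuples contain the lifts of a dense open subset of an affine space over $k$. Such a subset has points over all extensions of large degree.
\end{proof}

\sssec{}
Let $P_i\to P$ be the cover $y_1^2=a_1,\dots,y_i^2=a_i$, and let $X_i\subset P_i$ be the preimage of $X$. The scheme $P_i$ is smooth over $S$, and $X_i$ is smooth outside the preimage $Z_i$ of $Z$. At closed points of $Z_i$, the equation $f$ is still a unit multiple of $\pi$ modulo $\fm^2$. So $X_i$ is an arithmetic scheme with singular locus $Z_i$.

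\ssec{Logarithmic Euler classes}

\sssec{}\label{sssec:setup}
Fix $i$. In this subsection and the next we write $P,X,Z,\tilde X,a,b$ for $P_{i-1},X_{i-1},Z_{i-1},X_i,a_i,b_i$. We keep the notation $J$ for the pull-back of the original ideal. The divisors $D_a=\{a=0\}$ and $D_b=\{b=0\}$ are smooth over $S$, and each meets $X$ in a regular scheme. By Lemma \ref{lem:BS}, the ideal generated by $f$ and its derivatives contains $J^N$. At points of $D_a$, the derivatives along $D_a$ suffice.

\sssec{}
Let $D$ be $\varnothing$, $D_a$ or $D_b$. Let $E_D$ be the bundle of logarithmic $1$-jets of $\cL$:
$$0\to\Omega^1_{P/S}(\log D)\otimes\cL\to E_D\to\cL\to0.$$
The jet $\phi$ of $F$ vanishes exactly on $Z$. Outside $Z$ we have $E_D/\phi=\Omega^1_{P/S}(\log X+D)\otimes\cL$.

The line bundle $\omega_{P/S}\otimes\det E_D=\omega_{P/S}^2\otimes\cL^{N+1}(D)$ has a square root along $Z$, given by $\cH$ and the distinguished root of $\cL$. So $\cK(E_D,\phi)$ pushes forward to a class $e_D\in\Wt$. By Lemma \ref{lem:koszul}(3), $e_\varnothing=\pm e(X)$. We multiply all three classes by this sign.

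By Lemma \ref{lem:koszul}(2), and up to a sign that depends only on $N$, the class $e_D$ is the push-forward of the boundary along $Z$ of
\begin{equation}\label{eq:log}
\Omega^j_{P/S}(\log X+D)\otimes\cL(D)^{-1/2}.
\end{equation}
For $D=D_b$ the square root exists globally. It is $\mathcal N=\cL^{(\kappa+1)/2}\otimes\cH$.

\begin{lem}\label{lem:coh}
We have $e(\tilde X)=\langle2\rangle\bigl(e(X)+e_{D_a}\bigr)$ and $e_{D_a}=e_{D_b}$.
\end{lem}

\begin{proof}
Outside $Z$, the direct image of $\Omega^j(\log\tilde X)$ under the double cover is
$$\Omega^j(\log X)\ \oplus\ \Omega^j(\log X+D_a)\otimes\cH^{-1}.$$
This sum is orthogonal, and on each summand the trace pairing is twice the wedge pairing. The first equality follows from \eqref{eq:log}.

For the second, $\mathbf t$ identifies $(\cO(D_a),a)$ with $(\cO(D_b),b)$ modulo $J^\nu$. Hence it identifies $(E_{D_a},\phi)$ with $(E_{D_b},\phi)$ modulo $J^{\nu-1}$, compatibly with the square roots. By Jouanolou's trick there is an affine scheme that is a vector bundle torsor over $P$. Pulling back to it and completing along $J$ does not change Witt groups with support in $Z$.

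Over the resulting complete ring, our identification lifts to an isomorphism of bundles. It carries the first section to the second up to an error in $J^{\nu-1}E_{D_b}$. By \ref{sssec:setup}, the components of the first section generate an ideal containing $J^N$. So we can remove the error by a correction that vanishes modulo $J$. The square roots then correspond up to a unit in $1+J$, and such a unit is a square. The two Koszul forms are therefore isometric.
\end{proof}

\ssec{Invariance of the defect}

\begin{prop}\label{prop:inv}
There is a universal constant $c$, depending only on $N$, such that
$$\delta(\tilde X)\,c^{\mu(\tilde X)}=\delta(X)\,c^{\mu(X)}.$$
\end{prop}

\begin{proof}
Put $\mu^-=\mu(\tilde X)-\mu(X)$.

\step1 In suitable $\bP^1$-bundles over $P$, with fiber coordinates $(u:v)$, consider
$$Y=\{Fu^2=bv^2\},\qquad Y^+=\{Fu=bv\}.$$
The first equation makes sense because $\kappa$ is odd. Both are arithmetic schemes of relative dimension $N$, since $X$, $D_b$ and $X\cap D_b$ are regular. The scheme $Y^+$ is the quotient of $Y$ by $v\mapsto-v$. It is also the blow-up of $P$ along $X\cap D_b$.

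Let $\cG$ be the Kummer sheaf of $\sqrt{Fb}$, extended by zero to $P$. The direct image of $\Ql$ from $Y$ to $P$ is the sum of $\cG$ and the direct image from $Y^+$. The complex $R\Phi\,\cG$ is supported on $Z$, since $X+D_b$ has relative normal crossings elsewhere. Hence
$$V^-:=V(Y)-V(Y^+)=[R\Gamma(Z_{\bar k},R\Phi\,\cG)].$$

\step2 We claim that
\begin{equation}\label{eq:Vminus}
V^-=\sM\bigl(V(\tilde X)-V(X)\bigr).
\end{equation}
Let $z\in Z$ be a closed point. Trivialize $\cH$ near $z$, and trivialize $\cL$ so that $F$ becomes $f\equiv\pi\pmod{\fm_z^2}$. For a finite cover of a neighborhood of $z$ in $P$ or in $X$, write $\Phi_z$ for the class of the stalk at $z$ of the direct image of its vanishing cycles.

Decompose the cover $\{t^2=f,\ y^2=b\}$ into characters. The schemes $P$ and $\{y^2=b\}$ are smooth over $S$, so they have no vanishing cycles. With Theorem \ref{thm:square}(1) this gives
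\begin{align*}
[(R\Phi\,\cG)_z]&=\Phi_z\{t^2=f,\ y^2=b\}-\Phi_z\{t^2=f\}\\
&=-\sM\bigl(\Phi_z\{f=0,\ y^2=b\}-\Phi_zX\bigr).
\end{align*}
By Lemma \ref{lem:stalks}, it remains to show that $\{f=0,\ y^2=b\}$ and $\tilde X$ have isomorphic completions over $z$.

Modulo $J^\nu$, the function $b$ is $a$ times a unit with value $1$ at $z$. That unit is a square in the completion, so we may assume $b\equiv a\pmod{J^\nu}$. If $a(z)\neq0$ we are done. Otherwise let $R$ be the completed local ring of $\tilde X$ over $z$. Let $\mathfrak d\subset R$ be the ideal of maximal minors of the Jacobian matrix of $(f,\,y^2-a)$. It contains $J^NR$ by \ref{sssec:setup}. By Nakayama's lemma, the equations $(f,\,y^2-b)$ give the same ideal.

The tautological $R$-point solves the latter equations modulo $\fm\mathfrak d^2$. By Tougeron's lemma \cite[\S5]{Art69}, there is an exact solution congruent to it modulo $\fm\mathfrak d\subset\fm^2$. This solution defines a surjection between regular complete local $\cO$-algebras of the same dimension. It is therefore an isomorphism, and \eqref{eq:Vminus} follows.

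By Theorem \ref{thm:square}(2) and \eqref{eq:bloch}, we get $\dimtot V^-=\mu^-$ and
\begin{equation}\label{eq:etale}
\eps_0(V^-)=g^{\mu^-}\,\eps_0(V(\tilde X))/\eps_0(V(X)).
\end{equation}

\step3 Modulo $2$, the sheaf $\cG$ is the constant sheaf on $P\smallsetminus(X\cup D_b)$ extended by zero. Total dimensions depend only on reductions modulo $\ell=2$. Hence $\mu^-\equiv\mu(X)+\mu(X\cap D_b)\pmod2$. Since $V(Y^+)=V(X\cap D_b)(-1)$, we obtain
\begin{equation}\label{eq:parity}
\mu(Y^+)\equiv\mu(\tilde X)\pmod2.
\end{equation}

\step4 The involution splits $h(Y_K)$ as $\langle2\rangle h(Y_K^+)+h^-$. The anti-invariant cohomology is that of the Kummer connection on the complement of $X+D_b$. It is computed by $\Omega^\bullet(\log X+D_b)\otimes\mathcal N^{-1}$, with twice the wedge pairing. So $h^-$ is $\pm\langle2\rangle$ times the class of $H^j$ of \eqref{eq:log} on $P_K$. Therefore $\partial h^-=\pm\langle2\rangle e_{D_b}$.

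By Lemma \ref{lem:coh}, $e_{D_b}=\langle2\rangle e(\tilde X)-e(X)$, and this class has length congruent to $\mu^-$ modulo $2$. Apply \eqref{eq:even} to $Y$ and $Y^+$. For a universal constant $c_1$, we find
$$
\eps_0(V^-)=c_1^{\mu^-}q^{(N+1)\mu^-/2}\leg2^{\mu(Y^+)+\mu(\tilde X)}\,\frac{\gamma(e(\tilde X))}{\gamma(e(X))}.
$$
The power of $\leg2$ is trivial by \eqref{eq:parity}. The quotient $q^{N/2}/g$ is $(-\tau)^n$ times a universal constant. Comparison with \eqref{eq:etale} proves the proposition.
\end{proof}

\ssec{The top of the tower}

We return to the original $P$, $X$ and $Z$.

\begin{prop}\label{prop:zero}
If $r\ge N+3$, then $e(X_r)=0$.
\end{prop}

\begin{proof}
We may make an unramified extension of odd degree, since this is injective on $\Wt$. Put $U=P\smallsetminus Z$, and let $\rho:U_r\to U$ be the restriction of $P_r\to P$. By \eqref{eq:log}, it suffices to show that $\rho_*[\Omega^j_{U_r/S}(\log X_r)]$ vanishes in $W^N(U,\omega_{P/S}\otimes\cL)$.

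Take $\cH'$ sufficiently ample. Choose a section $\theta$ of $\Omega^1_{U/S}(\log X)\otimes\cH'$ that is general on both fibers. Then its restriction, as a form, to each $D_I\cap U$ has finitely many zeros in each fiber. Here $D_\varnothing=P$.

Suppose that a point of $U$ lies on exactly the $D_i$ with $i\in I$. Above it, $\rho^*\theta$ vanishes if and only if the restriction of $\theta$ to $D_I$ does. So the zeros of $\rho^*\theta$ lie over a closed set $T\subset U$ of codimension at least $N$. By Lemma \ref{lem:koszul}(1), our class is, up to sign and a twist by $\cH'^j$, the push-forward of the Euler class of $\rho^*\theta$. Thus it comes from $W^N_T(U,\omega_{P/S}\otimes\cL)$.

Let $x\in T$ have codimension $N$, and let $I=\{i:a_i(x)=0\}$. By d\'evissage our class has a component in $W(k(x))$. Near $x$, the Euler class is pulled back from the cover $\{y_i^2=a_i,\ i\in I\}$ along an \'etale map. By the projection formula, the component is a multiple of the trace form of that map, which is
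$$\bigotimes_{i\notin I}\langle2,2a_i(x)\rangle .$$
Since $|I|\le N$, this form lies in the cube of the fundamental ideal. That cube is zero, because $k(x)$ is a $p$-adic field or a global function field.

So the class comes from a group $W^N$ with support in finitely many points of codimension $N+1$. This group is zero by d\'evissage.
\end{proof}

\begin{prop}\label{prop:top}
If $r>N$, then $2^{r-N}$ divides $\mu(X_r)$, and $\eps_0(V(X_r))$ is congruent modulo $2^{r-N}$ to a root of unity of odd order.
\end{prop}

\begin{proof}
Stratify $Z$ by the sets $T_I$ on which exactly the $a_i$ with $i\in I$ vanish. We have $|I|\le N$. Let $X_I$ be the cover $\{y_i^2=a_i,\ i\in I\}$ of $X$. It is a universal homeomorphism over $T_I$. Near $T_I$, the map $X_r\to X_I$ is a torsor under $(\bZ/2)^{r-|I|}$, so the vanishing cycles of $X_r$ are pulled back from $X_I$. Apply Lemma \ref{lem:cong} to each stratum, and use \eqref{eq:bloch}.
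\end{proof}

\section{Odd relative dimension}\label{sec:odd}

\ssec{Proof of Theorem \ref{thm:B}}

\sssec{}\label{sssec:oddext}
By Theorem \ref{thm:A} we may assume that $n$ is odd. Then $\det V(X)$ is unramified, so $\eps_0(V(X))\in\bZ_2^\times$ by \ref{sssec:eps}(2). The right side of \eqref{eq:main} is $\pm q^{(n+1)\mu/2}$. Thus $\delta(X)\in\bZ_2^\times$.

An unramified extension of odd degree $d$ replaces $\delta(X)$ by $\delta(X)^d$. This follows from \ref{sssec:eps}(1) and the Davenport--Hasse relation. Such an extension does not change universal constants. Note that $x\mapsto x^d$ is bijective on $\bZ_2^\times$ and on each of its finite quotients.

\sssec{}
Suppose first that $X$ is a hypersurface. Let $c$ be the constant of Proposition \ref{prop:inv}, and let $r\ge N+3$. Construct the tower $X_1,\dots,X_r$ over an unramified extension of odd degree $d$. Since $\mu(X_r)$ is even, Proposition \ref{prop:inv} gives
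$$\bigl(\delta(X)\,c^{\mu(X)}\bigr)^d=\delta(X_r).$$

By Propositions \ref{prop:zero} and \ref{prop:top}, the right side of \eqref{eq:main} for $X_r$ is $q^{dN\mu(X_r)/2}$. This is congruent to $1$ modulo $2^{r-N}$. The left side lies in $\bZ_2^\times$, so the root of unity in Proposition \ref{prop:top} is $1$. Hence
$$\delta(X)\,c^{\mu(X)}\equiv1\pmod{2^{r-N}}$$
for all large $r$, and so $\delta(X)=c^{\mu(X)}$. Lemma \ref{lem:node} gives $c=1$.

\sssec{}
Now let $X\subset P$ be the zero locus of a regular section $\sigma$ of a bundle $\cE$ of rank $m\ge2$. We use the Cayley trick. Let $P'\to P$ be the bundle of lines in $\cE^\vee$, and let $X'\subset P'$ be the divisor of the section of $\cO(1)$ defined by $\sigma$. It is an arithmetic scheme of relative dimension $n+2(m-1)$.

The map $X'\to P$ is a $\bP^{m-1}$-bundle over $X$ and a $\bP^{m-2}$-bundle elsewhere. So $V(X')=V(X)(1-m)$, and $\mu(X')=\mu(X)$.

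On $X'$, the derivative of the equation along the fibers of $P'\to P$ is a regular section. Its zero scheme is the scheme $Q$ used to define $e(X)$. Lemma \ref{lem:koszul}(3) gives $e(X')=\pm e(X)$.

Since $\delta(X')=1$, we get $\delta(X)=c_2^{\mu(X)}$ for a universal constant $c_2$ depending on $(n,m)$. The quadric of Lemma \ref{lem:node} is a complete intersection in $\bP^{n+m}_S$, so $c_2=1$. \qed

\ssec{Proof of Theorem \ref{thm:C}}

\sssec{}
By \ref{sssec:oddext} and Theorem \ref{thm:B}, it suffices to show that $X$ becomes a zero locus after an unramified extension of odd degree.

Choose $\cH$ such that $\cH$ and $\omega_{X/S}\otimes\cH$ are very ample. They embed $X$ in a product $\bP^a\times\bP^b$ of relative dimension at least $3$. The line bundle $\tilde\omega=\cO(-1,1)$ restricts to $\omega_{X/S}$ and has no cohomology.

The curve $X_s$ has embedding dimension at most $2$. By \cite{AK79}, in a smooth projective variety of dimension at least $4$, a general hypersurface of large degree through such a curve is smooth. Its equation lifts to one vanishing on $X$. After an extension of odd degree, we can therefore cut down to a smooth projective $P\supset X$ of relative dimension $3$. If the degrees are large, Serre vanishing and duality give $H^1(P_s,\tilde\omega)=0$ at each step.

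\sssec{}
The line bundle $\mathcal D=\tilde\omega\otimes\omega_{P/S}^{-1}$ extends the determinant of the normal bundle of $X$. By Serre duality $H^2(P_s,\mathcal D^{-1})=0$, and hence $H^2(P,\mathcal D^{-1})=0$. So the generator of $\mathcal Ext^1(\mathcal I_X,\mathcal D^{-1})\simeq\cO_X$ lifts to a global extension
$$0\to\mathcal D^{-1}\to\cE^\vee\to\mathcal I_X\to0.$$
This is Serre's construction: $\cE$ is a vector bundle of rank $2$ with a section whose zero scheme is $X$. \qed

\ssec{Root numbers of Jacobians}

\sssec{}
A regular proper curve over $S$ is projective, so Theorem \ref{thm:C} applies. Put $H=H^1(X_{\bar K},\Ql)$. Specialization identifies $H^1(X_{\bar s},\Ql)$ with $H^{I_K}$ \cite[\S1]{Blo87}. Let $\Pi$ be the permutation representation on the components of $X_{\bar s}$. Then
$$V(X)=[H]-[H^{I_K}]+([\Pi]-1)(-1).$$
The local constant of the Weil--Deligne representation of $H$ is $\eps_0(H)/\det(-\Fr|H^{I_K})$. We have $\det(-\Fr|\Pi)=(-1)^h$. So this constant is $(-1)^{h-1}\eps_0(V(X))$ times a power of $q$. Dividing \eqref{eq:main} by its absolute value gives the corollary. \qed

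\end{document}
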